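# Pairwise independence suffices for matroid prophet inequalities in characteristic zero, and in no other characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gupta, Hu, Kehne and Levin asked which classes of matroids admit good prophet inequalities when the values are only pairwise independent. We answer this for the linear matroids over every field. Every matroid representable in characteristic zero has a 1/4-competitive prophet inequality and a 1/4-balanced online contention resolution scheme under pairwise independence. The algorithms use only the marginals, and the arrival order may depend on all realized values. Offline we obtain the optimal balance 1/2. The best previous guarantees for this class in rank $r$ were $\Omega(1/\log r)$ for prophet inequalities and $\Omega(1/r)$ for contention resolution. In every positive characteristic, we show that even $r^{0.99}$-wise independence gives no constant guarantee. The main tool is an online algorithm that selects linearly independent vectors with probabilities controlled by pairwise inner products alone.

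## 1. Introduction

### 1.1 The problems

Let $M=(E,\mathcal I)$ be a finite matroid of rank $r$, and let $P(M)$ be its independent-set polytope. Loops can be deleted, so we assume there are none. Logarithms in quantitative bounds have base 2.

In the *prophet problem*, the elements have nonnegative integrable random values $X_e$, revealed one at a time. An algorithm irrevocably accepts or rejects each element and must keep the accepted set independent. It is *$c$-competitive* if its expected value is at least $c\,\mathbb E\max_{S\in\mathcal I}\sum_{e\in S}X_e$.

In *contention resolution*, a random set $R\subseteq E$ of active elements has marginals $x\in P(M)$. A contention resolution scheme (CRS) outputs an independent set $S\subseteq R$. It is *$c$-balanced* if $\Pr[e\in S]\ge c\Pr[e\in R]$ for all $e$. An online scheme (OCRS) learns whether each element is active on arrival and must decide immediately.

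Our algorithms allow the arrival order to be **any function of the entire realization** of $X$ or $R$. The order may not depend on the algorithm's private coins. This adversary is stronger than the usual fixed-order adversary, but weaker than the *almighty* adversary, who also sees the coins. Our impossibility results hold for a fixed, known order and a known joint distribution.

### 1.2 Previous results

Under mutual independence, every matroid has a 1/2-competitive prophet inequality [KW12] and a constant-balanced OCRS [FSZ16]. Under pairwise independence, the following was known.

* **Rank one.** Caragiannis, Gravin, Lu and Wang [CGLW21] proved the first constant prophet inequality. Abdallah and Wajc [AW26] recently placed the optimal ratio between $0.439$ and $0.474$.
* **General matroids.** Dughmi, Kalayci and Patel [DKP24] showed that the optimal guarantees are $\Theta(1/\log r)$ for prophet inequalities and $\Theta(1/r)$ for contention resolution. Their hard instances are linear matroids over finite fields.
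* **Special classes.** Gupta, Hu, Kehne and Levin [GHKL24] obtained $1-O(r^{-1/5})$ for uniform matroids. They obtained $1/4$, $1/8$, $1/12$, $1/36$ and $1/134$ for transversal, graphic, cographic, regular and laminar matroids, respectively. [DKP24] obtained constants for matroids with the constant *partition property*, which reduces the problem to rank one. These results hold against the almighty adversary.

For real- or complex-representable matroids, I know of no earlier guarantee beyond the general ones, even for offline contention resolution.

The recent solutions of the matroid secretary and single-sample prophet problems [S26, ABH+26] require random arrival order and mutual independence, respectively. The OCRS of [ANN26] for complex-representable matroids also assumes mutual independence.

### 1.3 New results

**Theorem 1 (characteristic zero).** Let $M$ be representable over a field of characteristic zero. Under pairwise independence, $M$ has

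* (a) a $1/4$-balanced OCRS;
* (b) a $1/4$-competitive prophet inequality;
* (c) a $1/2$-balanced offline CRS.

All three algorithms depend only on $M$ and the marginal distributions.

The constant in (c) is optimal already in rank one [GHKL24]. By this bound and [AW26], (a) and (b) are within a factor of two of optimal.

Theorem 1 covers every class treated in [GHKL24]. It also covers all gammoids, generic rigidity matroids in every dimension, and algebraic matroids in characteristic zero. Section 4 extends it to bounded pairwise correlation and to matroid intersections.

**Theorem 2 (positive characteristic).** Let $p$ be a prime and let $2\le t\le r$.

* (a) There is a $t$-wise independent instance on an $\mathbb F_p$-representable matroid of rank $r$ on which no offline CRS has balance greater than $(2t\lceil 2\log r\rceil+1)/r$.
* (b) Suppose $L=\lfloor\log (r/(8t\log r))\rfloor\ge2$. There is a $t$-wise independent prophet instance on an $\mathbb F_p$-representable matroid of rank $r$ on which no algorithm is better than $20/L$-competitive.

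Thus, for general matroid prophet inequalities, $r^{0.99}$-wise independence is no better than pairwise independence, up to a constant factor. Every field of characteristic $p$ contains $\mathbb F_p$, so the two theorems give a dichotomy.

**Corollary.** For a field $\mathbb F$, the following are equivalent.

1. $\mathbb F$ has characteristic zero.
2. The $\mathbb F$-representable matroids admit a constant prophet inequality under pairwise independence.
3. They admit one under $t$-wise independence for some fixed $t\ge 2$.

The same equivalence holds for online and for offline contention resolution.

Theorem 1 cannot be obtained from the partition property. In Section 6 we show that this property fails polynomially even over $\mathbb Q$.

### 1.4 The main tool

Once we condition on an element being active, pairwise independence tells us only the marginals of the others. We therefore want its acceptance probability to be controlled by a *sum of pairwise terms*. Linear dependence is not a pairwise notion, but such control is still possible.

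For $\gamma\in(0,1]$ and $\ell\ge0$, put
$$F_\gamma(\ell)=\frac{4\gamma}{(1+\gamma)^2}\left(\frac{\max\{0,\,1-\gamma\ell\}}{1+\gamma\ell}\right)^2 .$$

**Theorem 3 (online selection).** Fix $\gamma\in(0,1]$. There is a randomized online algorithm with the following property. On every fixed sequence of unit vectors $v_1,\dots,v_m\in\mathbb C^r$, unknown in advance, the accepted vectors are always linearly independent, and
$$\Pr[v_i\text{ is accepted}]\ \ge\ F_\gamma\Big(\sum_{j<i}|v_j^*v_i|^2\Big)\qquad\text{for every }i.$$
The algorithm uses $O(r^2)$ arithmetic operations per vector.

Subsampling and then selecting greedily has no such guarantee. Take orthonormal vectors $z,w_1,\dots,w_n$. Present the pairs $w_j$ and $(w_j+\varepsilon z)/\sqrt{1+\varepsilon^2}$, and then present $z$. For large $n$, greedy spans $z$ before it arrives with probability close to one. Yet the sum of squared inner products with $z$ is at most $n\varepsilon^2$, which can be arbitrarily small.

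## 2. Proof of Theorem 3

Set
$$c=\frac{2\gamma}{1+\gamma},\qquad \lambda=2c-c^2=\frac{4\gamma}{(1+\gamma)^2}\le 1,\qquad K_i=I-c\,v_iv_i^* .$$
Then
$$K_i^*K_i=I-\lambda v_iv_i^*,\qquad c^2/\lambda=\gamma. \tag{1}$$

The algorithm maintains a random matrix that annihilates all accepted vectors. Accepting a vector performs an elimination step. Rejecting it performs a step in the opposite direction, so that the two cancel in expectation. A similar cancellation occurs in the sequential sampling of determinantal point processes.

> **Algorithm.** Start with $T_0=I$. When $v_i$ arrives, compute
> $$y_i=T_{i-1}v_i,\qquad \alpha_i=v_i^*y_i .$$
> If $\alpha_i=0$, reject $v_i$ and set $q_i=0$ and $N_i=K_i$. Otherwise, accept $v_i$ with probability
> $$q_i=\lambda\,|\alpha_i|^2/\|y_i\|^2\in(0,1].$$
> Set $\zeta_i=1$ on acceptance and $\zeta_i=-q_i/(1-q_i)$ on rejection, and put
> $$N_i=K_i-\frac{\zeta_i}{\alpha_i}\,(K_iy_i)\,v_i^* .$$
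> In all cases set $T_i=N_iT_{i-1}$.

Since $N_i-I$ has rank at most one, each step takes $O(r^2)$ operations.

**Lemma 4.** The accepted vectors are linearly independent.

*Proof.* If $v_i$ is accepted, then $T_iv_i=N_iy_i=(1-\zeta_i)K_iy_i=0$. Hence $T_jv_i=0$ for all $j\ge i$. A vector $v_j$ can be accepted only if $T_{j-1}v_j\neq0$, so it lies outside the span of the previously accepted vectors. ∎

**Lemma 5.** For every $i$,
$$\mathbb E\,T_i=K_i\cdots K_1\qquad\text{and}\qquad\mathbb E\,T_i^*T_i\preceq I.$$

*Proof.* Condition on the first $i-1$ decisions. By induction, it suffices to show that conditionally $\mathbb E N_i=K_i$ and $\mathbb E N_i^*N_i\preceq I$. This is clear if $\alpha_i=0$. Otherwise (1) gives
$$\|K_iy_i\|^2=\|y_i\|^2-\lambda|\alpha_i|^2=(1-q_i)\|y_i\|^2 .$$

If $q_i=1$, then $K_iy_i=0$, so again $N_i=K_i$.

If $q_i<1$, then $\mathbb E\zeta_i=0$ and $\mathbb E\zeta_i^2=q_i/(1-q_i)$. Thus $\mathbb EN_i=K_i$, and the cross terms in $N_i^*N_i$ have mean zero. Therefore
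$$\mathbb E N_i^*N_i=K_i^*K_i+\frac{q_i}{1-q_i}\cdot\frac{(1-q_i)\|y_i\|^2}{|\alpha_i|^2}\,v_iv_i^*=K_i^*K_i+\lambda v_iv_i^*=I.\qquad ∎$$

It remains to understand the deterministic product $K_i\cdots K_1$. For $\gamma=1$, the next lemma is a form of Gao's quantum union bound [G15]. The proof adapts that of O'Donnell and Venkateswaran [OV21].

**Lemma 6.** Let $z$ be a unit vector and let $\ell=\sum_{j\le i}|v_j^*z|^2$. Then
$$|z^*K_i\cdots K_1z|\ge\frac{1-\gamma\ell}{1+\gamma\ell}.$$

*Proof.* Put $z_0=z$, $z_j=K_jz_{j-1}$, $a_j=v_j^*z_{j-1}$ and $\beta=z^*z_i$. Telescoping, and using (1),
$$1-\beta=c\sum_{j\le i}a_j\,z^*v_j,\qquad \lambda\sum_{j\le i}|a_j|^2=1-\|z_i\|^2\le1-|\beta|^2 .$$
By Cauchy–Schwarz,
$$(1-|\beta|)^2\le|1-\beta|^2\le c^2\ell\sum_{j\le i}|a_j|^2\le\gamma\ell\,(1-|\beta|^2).$$
If $|\beta|=1$, the claim is trivial. Otherwise divide by $1-|\beta|$ and rearrange. ∎

*Proof of Theorem 3.* Independence is Lemma 4. In every outcome, $\sqrt\lambda\,|\alpha_i|=\sqrt{q_i}\,\|y_i\|$. Lemma 5 gives $\mathbb E\|y_i\|^2\le1$. So, by Cauchy–Schwarz,
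$$\lambda\,|\mathbb E\alpha_i|^2\le\mathbb Eq_i\cdot\mathbb E\|y_i\|^2\le\mathbb Eq_i=\Pr[v_i\text{ is accepted}].$$
Lemma 5 also gives $\mathbb E\alpha_i=v_i^*K_{i-1}\cdots K_1v_i$. Now apply Lemma 6 to the first $i-1$ vectors, with $z=v_i$. ∎

We record three properties of $F_\gamma$.

* **(F1)** $F_\gamma$ is nonincreasing and convex. Indeed, $\max\{0,\,2/(1+\gamma\ell)-1\}$ is nonnegative, nonincreasing and convex, and hence so is its square.
* **(F2)** Let $\gamma_0=3-2\sqrt2$. Both factors of $F_{\gamma_0}(1)$ equal $1/2$, so $F_{\gamma_0}(1)=1/4$. For $\kappa\ge1$, it follows that $F_{\gamma_0/\kappa}(\kappa)\ge1/(4\kappa)$.
* **(F3)** $F_1(\ell)\ge1-4\ell$ for all $\ell\ge0$.

## 3. From the matroid polytope to unit vectors

This is the only step that uses the hypothesis on the field. It is a version of the radial isotropic position of Barthe [B98] and Forster [F02]. We include a proof that also handles the boundary of the polytope. Rescaling followed by a second-moment estimate also underlies the rank bounds for design matrices in [BDWY11].

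**Lemma 7.** Let $M$ be representable in characteristic zero, and let $x\in P(M)$. There are unit vectors $(v_e)_{e\in E}$ in $\mathbb C^r$ such that

* (i) if $(v_e)_{e\in S}$ is linearly independent, then $S\in\mathcal I$;
* (ii) $\sum_e x_e\,v_ev_e^*\preceq I$.

*Proof.* The entries of a representation generate a finitely generated extension of $\mathbb Q$, which embeds in $\mathbb C$. So $M$ is represented by nonzero vectors $a_e\in\mathbb C^r$. Since $M$ is loopless, $P(M)$ has full dimension.

First suppose that $P(M)$ contains a ball of radius $\rho>0$ around $x$. For $s\in\mathbb R^E$, define
$$B(s)=I+\sum_e\exp(s_e)\,a_ea_e^*,\qquad \Phi(s)=\ln\det B(s)-\langle x,s\rangle .$$
By the Cauchy–Binet formula,
$$\det B(s)=\sum_{S\in\mathcal I}g_S\exp\langle\mathbf 1_S,s\rangle,$$
where $g_S>0$ is the Gram determinant of $(a_e)_{e\in S}$ and $g_\emptyset=1$. Hence
$$\Phi(s)\ \ge\ \min_{S\in\mathcal I}\ln g_S+\max_{S\in\mathcal I}\langle\mathbf 1_S-x,s\rangle\ \ge\ \min_{S\in\mathcal I}\ln g_S+\rho\|s\| .$$
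So $\Phi$ has a minimizer $s$. Write $B=B(s)$. The vanishing of the gradient says that
$$\exp(s_e)\,a_e^*B^{-1}a_e=x_e\qquad\text{for all }e.$$
Put $v_e=B^{-1/2}a_e/\|B^{-1/2}a_e\|$. These vectors represent $M$, and
$$\sum_ex_ev_ev_e^*=B^{-1/2}(B-I)B^{-1/2}\preceq I .$$

For general $x$, take interior points converging to $x$, and pass to a subsequence along which all the unit vectors converge. Property (ii) passes to the limit. So does (i), because a limit of linearly dependent families is linearly dependent. ∎

## 4. Proof of Theorem 1

Given $x\in P(M)$, fix vectors as in Lemma 7. For an active set $R$, define the *load* of $e$ by
$$\ell_e=\sum_{f\in R\setminus\{e\}}|v_f^*v_e|^2 .$$
Lemma 7(ii) gives
$$\sum_{f\in E}x_f\,|v_f^*v_e|^2\le1\qquad\text{for every }e. \tag{2}$$

**(a) Online contention resolution.** Feed the vectors of the active elements to the algorithm of Theorem 3 as they arrive. The accepted set $S$ is independent by Lemma 7(i).

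Condition on $R$ and on the order. The input sequence is then fixed, and the algorithm's coins are independent of it. Since $F_\gamma$ is nonincreasing,
$$\Pr[e\in S\mid R,\text{ order}]\ge F_\gamma(\ell_e)\qquad\text{whenever }e\in R. \tag{3}$$
Pairwise independence and (2) give $\mathbb E[\ell_e\mid e\in R]\le1$. Take $\gamma=\gamma_0$. By Jensen's inequality, (F1) and (F2),
$$\Pr[e\in S\mid e\in R]\ge F_{\gamma_0}(1)=1/4 .$$

**(b) The prophet inequality.** We use the standard ex ante relaxation, as in [FSZ16]. For $u\in[0,1]$, let
$$G_e(u)=\max\big\{\mathbb E[X_e\,h(X_e)]\ :\ 0\le h\le1,\ \mathbb E\,h(X_e)=u\big\}.$$
A threshold rule with random tie-breaking attains this maximum. The function $G_e$ is continuous and depends only on the law of $X_e$.

Choose $x\in P(M)$ maximizing $\sum_eG_e(x_e)$. The prophet's selection probabilities lie in $P(M)$. Taking $h(X_e)=\Pr[\text{the prophet selects }e\mid X_e]$ therefore shows that the prophet's expected value is at most $\sum_eG_e(x_e)$.

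Let $h_e$ attain $G_e(x_e)$. When $e$ arrives, declare it active with probability $h_e(X_e)$, using a fresh coin. Run the scheme from (a) on the active elements. Inequality (3) remains valid when we also condition on all values and activation coins.

Conditional on $X_e$ and on the activation coin of $e$, every $f\ne e$ is active with probability $x_f$. By (2), the conditional mean of $\ell_e$ is at most one. Conditional Jensen gives
$$\mathbb E[X_e\mathbf 1_{e\in S}]\ \ge\ \mathbb E[X_e\mathbf 1_{e\in R}\,F_{\gamma_0}(\ell_e)]\ \ge\ \tfrac14\,\mathbb E[X_e\mathbf 1_{e\in R}]=\tfrac14G_e(x_e).$$
Summing over $e$ proves (b).

**(c) Offline contention resolution.** Given $R$, regard $A=\sum_{f\in R}v_fv_f^*$ as a positive definite operator on $W=\operatorname{span}\{v_f:f\in R\}$. Put $u_f=A^{-1/2}v_f$, so that $\sum_{f\in R}u_fu_f^*=I_W$.

For $Q\subseteq R$, let $\Pi$ be the orthogonal projection onto $\operatorname{span}\{u_f:f\in Q\}$. Then
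$$\sum_{f\in Q}\|u_f\|^2\le\sum_{f\in R}\|\Pi u_f\|^2=\operatorname{tr}\Pi\le\operatorname{rank}_M(Q),$$
where the last step is Lemma 7(i). By Edmonds' description of the matroid polytope, there is a random independent set $S\subseteq R$ that contains each $e\in R$ with probability
$$\|u_e\|^2=v_e^*A^{-1}v_e\ \ge\ \frac1{v_e^*Av_e}=\frac1{1+\ell_e}.$$
Output this set. Since $\mathbb E[\ell_e\mid e\in R]\le1$, Jensen's inequality gives balance $1/2$. ∎

### Two extensions

**Corollary 8 (bounded pairwise correlation).** Let $M$ be representable in characteristic zero, and let $x\in P(M)$ and $\kappa\ge1$ be known. Suppose that $\Pr[f\in R\mid e\in R]\le\kappa x_f$ for all $e\neq f$. Then there are a $1/(4\kappa)$-balanced OCRS and a $1/(1+\kappa)$-balanced offline CRS.

*Proof.* By (2), $\mathbb E[\ell_e\mid e\in R]\le\kappa$. Repeat the proof of (a) with $\gamma=\gamma_0/\kappa$, and repeat the proof of (c). ∎

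In particular, pairwise negative correlation suffices for (a) and (c). The same argument shows that an approximate solution of Lemma 7, with $(1+\varepsilon)I$ in (ii), loses only a factor $1+\varepsilon$.

**Corollary 9 (intersections).** Let $M_1,\dots,M_n$ be characteristic-zero matroids on subsets $E_j\subseteq E$, with each element in at most $k$ of the $E_j$. Call $S$ feasible if every $S\cap E_j$ is independent in $M_j$. Under pairwise independence, there is a $1/(16k)$-competitive prophet inequality. There is also a $1/(16k)$-balanced OCRS for the polytope
$$P=\{x\in[0,1]^E: x|_{E_j}\in P(M_j)\text{ for all }j\}.$$

*Proof.* Retain each active element independently with probability $b=1/(8k)$. For each $j$, run the scheme from (a) with $\gamma=1$ on all retained elements of $E_j$, regardless of the decisions of the other runs. Select a retained element if every run that sees it accepts it.

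Given that $e$ is retained, its expected load in each run is at most $b$. By (3), (F3) and a union bound, the balance is at least $b(1-4kb)=1/(16k)$. For the prophet inequality, maximize $\sum_e G_e(x_e)$ over $P$ and condition on $X_e$ as in (b). ∎

## 5. Positive characteristic: proof of Theorem 2

We use two ideas from [DKP24]. Random linear maps turn linear independence into stochastic independence, and nested subspaces with increasing values are hard for online algorithms. The construction below adds a translation step, which gives exact $t$-wise independence for every $t$.

**Lemma 10.** If $m\ge2$ and $k\ge t\lceil\log m\rceil$, then $\mathbb F_p^k$ contains $m$ vectors of which any $t$ or fewer are linearly independent.

*Proof.* Let $s=\lceil\log m\rceil$. Take the Vandermonde vectors $(1,a,\dots,a^{t-1})$ for $m$ distinct elements $a\in\mathbb F_{p^s}$, and view them in $\mathbb F_p^{ts}$. ∎

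### 5.1 The construction

Fix a finite label set $\mathcal L$ and $\varepsilon\in(0,1]$. Let $(\sigma_i)_{i\in\mathcal L}$ be a possibly random family in $\mathbb F_p^D$ in which any $t$ or fewer vectors are always linearly independent.

The matroid has ground set $\mathcal L\times(\mathbb F_p^r\setminus\{0\})$, and the element $(i,u)$ is represented by $u$. Draw the following independently of each other and of $\sigma$:

* a uniformly random linear map $\Lambda:\mathbb F_p^D\to\mathbb F_p^r$;
* for each label $i$, a set $B_i\subseteq\mathbb F_p^r$ containing each point independently with probability $\varepsilon p^{-r}$.

Put $Y_i=\Lambda\sigma_i$. Call label $i$ *on* if $B_i\ne\emptyset$. This happens with probability at least $1-\exp(-\varepsilon)$.

If $i$ is on, let $b_i$ be the first point of $B_i$ in some fixed order, and put $A_i=B_i-b_i+Y_i$. Otherwise put $A_i=\emptyset$. Define
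$$R=\{(i,u):u\in A_i,\ u\neq0\}.$$
An element of $R$ is *planted* if it has the form $(i,Y_i)$, and *stray* otherwise.

**Lemma 11.** The set $R$ is $t$-wise independent, with all marginals equal to $\varepsilon p^{-r}$. Each label has at most $\varepsilon^2/2$ stray elements in expectation.

*Proof.* Fix at most $t$ labels. For every outcome of $\sigma$, their vectors $Y_i$ are independent and uniform. So this also holds unconditionally, and their sets $A_i$ are mutually independent.

Given a nonempty $B_i$, the shift $Y_i-b_i$ is uniform. The law of $B_i$ is translation invariant, so $A_i$ has the same product law as $B_i$. Any $t$ elements involve at most $t$ labels, which proves the first claim.

The number of stray elements with label $i$ is at most $\binom{|B_i|}2$, whose mean is at most $\varepsilon^2/2$. ∎

### 5.2 Proof of Theorem 2(a)

Take $r^2$ labels, $\varepsilon=1/r$ and $D=t\lceil2\log r\rceil$. Take $\sigma$ from Lemma 10, and let $x$ be the vector of marginals of $R$.

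A set of rank $j\ge1$ has $x$-mass at most $r(p^j-1)/p^r$. This is at most $j$, because $(p^j-1)/j$ increases with $j$. So $x\in P(M)$. Also $x(E)=r(1-p^{-r})\ge r/2$.

The planted elements lie in the image of $\Lambda$, and the expected number of stray elements is at most $1/2$. Hence $\mathbb E\operatorname{rank}(R)\le D+1/2$. A $c$-balanced scheme must therefore satisfy $cr/2\le D+1/2$. ∎

### 5.3 Proof of Theorem 2(b)

**Parameters.** Put
$$s=\lceil2\log(tL^2)\rceil,\qquad k=ts,\qquad n=2^{L-1},\qquad D=2kn .$$
Since $s\ge6$, we have $2^s=2^{s/2}\,2^{s/2}\ge tL^2s=kL^2$. So Lemma 10 gives vectors
$$\tau_{j,a,h}\in\mathbb F_p^k\qquad(0\le j<L,\ a\in[k],\ h\in[L]),$$
any $t$ or fewer of which are linearly independent.

Since $t,L\le r$, we also have $s\le7\log r$. Thus $D=2^Lk\le7r/8$, and in particular $D\le r-1$.

**The instance.** Write $\mathbb F_p^D$ as a direct sum of $n$ *blocks*, each a copy of $\mathbb F_p^{2k}$. Let $J_0=[n]$. For $1\le j<L$, let $J_j$ be a uniformly random half of $J_{j-1}$. Then $J_{L-1}=\{b^*\}$ is a single block. Put $J_L=\emptyset$.

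The labels of *level* $j$ are the tuples $(j,i,a,h)$ with $i\in[n/2^j]$, $a\in[k]$ and $h\in[L]$. The vector $\sigma_{(j,i,a,h)}$ is $(\tau_{j,a,h},\mathbf e_a)$, placed in the $i$-th smallest block of $J_j$. Here $\mathbf e_a$ is a standard basis vector of $\mathbb F_p^k$.

Distinct labels in the same block have distinct triples $(j,a,h)$. Hence any $t$ or fewer of the $\sigma$'s are linearly independent.

Apply the construction with $\varepsilon=1/L$. An element of level $j$ has value $2^j$ if it lies in $R$, and value $0$ otherwise. By Lemma 11, the values are $t$-wise independent. Elements arrive in a fixed order of nondecreasing level.

**The prophet.** The map $\Lambda$ is injective with probability at least $1-p^{D-r}\ge1/2$. Suppose that it is injective.

For each level $j$, block $b\in J_j\setminus J_{j+1}$ and index $a\in[k]$, there are $L$ corresponding labels. At least one of them is on with probability at least $1-1/\mathrm e$. If so, select one of their planted elements.

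The selected set is independent, because of the coordinates $\mathbf e_a$ and the direct sum. Since $|J_j\setminus J_{j+1}|\ge n/2^{j+1}$, the prophet's expected value is at least
$$\frac12\Big(1-\frac1{\mathrm e}\Big)\sum_{j<L}2^j\cdot\frac n{2^{j+1}}\cdot k\ \ge\ \frac{nkL}8 .$$

**An online algorithm.** The expected total value of all stray elements is at most
$$\sum_{j<L}2^j\cdot\frac{nkL}{2^j}\cdot\frac1{2L^2}=\frac{nk}2 .$$

Let $Z_{b,j}$ count the accepted planted elements of level $j$ whose $\sigma$-vector lies in block $b$. The image of a block has dimension at most $2k$, so $\sum_jZ_{b,j}\le2k$ for every $b$.

The numbers $(Z_{b,j})_b$ are determined by $J_0,\dots,J_j$, the map $\Lambda$, the sets $B_i$ and the algorithm's coins. Given all of these, $b^*$ is uniform in $J_j$. Therefore
$$\mathbb EZ_{b^*,j}=\frac{2^j}n\,\mathbb E\sum_bZ_{b,j}.$$
The expected value of the accepted planted elements is thus
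$$\sum_j2^j\,\mathbb E\sum_bZ_{b,j}=n\,\mathbb E\sum_jZ_{b^*,j}\le2nk .$$
So the algorithm earns at most $5nk/2$ in expectation, and its competitive ratio is at most $20/L$. ∎

## 6. The partition property fails in characteristic zero

Call a family of disjoint sets $E_1,\dots,E_m\subseteq E$ *admissible* if choosing at most one element from each always gives an independent set. A matroid has the *$\alpha$-partition property* if there is a random admissible family such that, for all weights $w\ge0$,
$$\mathbb E\sum_i\max_{e\in E_i}w_e\ \ge\ \alpha\max_{S\in\mathcal I}w(S).$$

Abdolazimi, Karlin, Klein and Oveis Gharan [AKKO21] showed that no constant $\alpha$ works for complete binary matroids, and [DKP24] strengthened their bound. We show that the same failure occurs over $\mathbb Q$. Together with Theorem 1, this shows that the partition property is not necessary for constant guarantees under pairwise independence.

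**Proposition 12.** If the matroid of the vectors $\{-1,1\}^r\subseteq\mathbb Q^r$ has the $\alpha$-partition property, then $\alpha\le3r^{-1/10}$.

*Proof.* Fix an admissible family, and let $\mu_i$ be the uniform measure of $E_i$. Put $\beta=r^{-9/10}$, and call $E_i$ *small* if $\mu_i\le\beta$. Let $A$ be the union of the small parts, and let $\mu$ be its measure. We first bound $\mu$.

Choose independent uniform $a,b\in\{-1,1\}^r$ and a uniform subset $J\subseteq[r]$. Swap the coordinates of $a$ and $b$ in $J$ to obtain $a'$ and $b'$. For every fixed $J$, two applications of Cauchy–Schwarz give
$$\Pr[a,b,a',b'\in A]\ge\mu^4.$$
Since $a+b=a'+b'$, the four vectors cannot lie in four different parts. So on this event, two of them lie in the same small part.

The pairs $(a,b)$ and $(a',b')$ each consist of independent uniform vectors. Each lies in a common small part with probability at most $\beta\mu$.

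The other four pairs are $1/2$-correlated. The small-set expansion theorem [O14, §9.5] states that a $\rho$-correlated pair lies in a set of measure $\nu$ with probability at most $\nu^{2/(1+\rho)}$. So each of these pairs lies in a common small part with probability at most $\sum_{i\text{ small}}\mu_i^{4/3}\le\beta^{1/3}\mu$.

It follows that $\mu^4\le6\beta^{1/3}\mu$, and hence $\mu\le2\beta^{1/9}=2r^{-1/10}$.

Now fix a basis of $\mathbb Q^r$ inside $\{-1,1\}^r$. Multiply all its members coordinatewise by one uniform sign vector. This gives a random basis in which each member is uniform. The expected number of parts that it meets is at most
$$1/\beta+r\mu\le3r^{9/10}.$$
This bound holds for every admissible family. Taking $w$ to be the indicator of the random basis and averaging gives $\alpha r\le3r^{9/10}$. ∎

## 7. What remains open

The proof of Theorem 3 needs the input sequence to be independent of the algorithm's coins. Whether characteristic-zero matroids admit a constant guarantee against the almighty adversary remains open. The optimal online constants also remain open, as the optimal prophet ratio does even in rank one.
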